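\documentclass[11pt,letterpaper]{amsart}

\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\TT}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\K}{\mathrm K}
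\newcommand{\KNA}{\mathrm K^{\mathrm{NA}}}
\newcommand{\hK}{\widehat{\mathrm K}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Fut}{\operatorname{Fut}}
\newcommand{\CPSH}{\operatorname{CPSH}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Xan}{X^{\mathrm{an}}}
\newcommand{\Xdiv}{X^{\mathrm{div}}}
\newcommand{\vtriv}{v_{\mathrm{triv}}}

\title[A sharp comparison of stability notions]{A sharp algebraic comparison of $\widehat{\mathrm K}$-stability and $\mathrm K^\beta$-semistability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a polarised klt pair, we prove algebraically that four conditions are equivalent: $\hK$-stability, uniform $\hK$-stability, uniform $\K^\beta$-stability for all large $\beta$, and $\K^\beta$-semistability for a single $\beta$. The same holds modulo any torus of automorphisms. For manifolds with finite automorphism group, the first equivalence answers a question of Boucksom--Jonsson. We deduce it from the existence of a finite-energy metric computing the stability threshold, which we construct as a generic limit. We also show that in dimension $n$ the $\hK$- and $\K^\beta$-thresholds differ by at least $c\beta^{-n}$ and at most $C\beta^{-1}$ for large $\beta$, with explicit constants. The first bound is an equality on every principally polarised abelian variety, and the second rate is attained by projective space.
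\end{abstract}

\maketitle

\section{Introduction}

The Yau--Tian--Donaldson problem asks for an algebraic description of the polarised manifolds $(X,L)$ carrying a constant scalar curvature K\"ahler (cscK) metric. It has recently received several answers. Building on work of Li \cite{Li22}, Boucksom--Jonsson showed that a cscK metric exists exactly when $(X,L)$ is $\hK$-polystable, and exactly when it is uniformly $\hK$-polystable \cite[Theorem A]{BJ26}. These conditions test the non-Archimedean Mabuchi functional $\KNA$ on the completion $\cE^1$ of the space $\cH$ of ample test configurations. Their equivalence was obtained analytically, and the introduction of \cite{BJ26} asks for a direct algebraic proof. Trusiani \cite{Tru26} later showed that the uniform condition may be tested on $\cH$.

Darvas--Zhang \cite{DZ25} instead deformed $\KNA$ to functionals $\K^\beta\leq\KNA$ on $\cH$. They showed that a unique cscK metric exists if and only if $(X,L)$ is uniformly $\K^\beta$-stable for some $\beta$. In \cite[Theorem 1.6]{DZ26}, using strict concavity of an energy attached to geodesic rays, they weakened this condition to $\K^\beta$-semistability. They also report an independent manuscript, which we have not seen, containing the same result and a version with continuous automorphisms.

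The two theories were compared algebraically by Papazachariou. For smooth $X$ with $\Aut^0(X,L)$ trivial, he proved that uniform $\hK$-polystability is equivalent to uniform $\K^\beta$-stability for large $\beta$ \cite[Theorem 1.1]{Pap26}, one direction relying on \cite{Tru26}. For K-semistable manifolds, he also showed that the corresponding thresholds differ by $O(\beta^{-1/2})$.

In this paper we remove the uniformity from both sides of that comparison, allow klt singularities, and find the optimal rates. Let $(X,B;L)$ be a polarised klt pair of dimension $n$, and let $J$ be the non-Archimedean $J$-functional. Our first result makes no assumption on automorphisms.

\begin{theorem}[See Theorem \ref{thm:main}]\label{thm:intro-main}
The following conditions are equivalent:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $(X,B;L)$ is $\hK$-stable, i.e.\ $\KNA(\varphi)>0$ for all nonconstant $\varphi\in\cE^1$;
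\item it is uniformly $\hK$-stable, i.e.\ $\KNA\geq\gamma J$ on $\cE^1$ for some $\gamma>0$;
\item it is uniformly $\K^\beta$-stable for every sufficiently large $\beta$;
\item it is $\K^\beta$-semistable for some $\beta>0$, i.e.\ $\K^\beta\geq0$ on $\cH$.
\end{enumerate}
\end{theorem}

For manifolds these equivalences follow from \cite{BJ26,DZ25,DZ26} by way of cscK metrics. Our proof uses neither K\"ahler metrics nor \cite{Tru26}. Thus (i)$\Rightarrow$(ii) answers the question of Boucksom--Jonsson when $\Aut^0(X,L)$ is trivial. For singular pairs, the implications (i)$\Rightarrow$(ii) and (iv)$\Rightarrow$(ii) are, to our knowledge, new as statements. For singular $X$ we use the envelope property, recently established in \cite{FHX26}. The theorem is false for log canonical pairs (Remark \ref{rem:lc}).

To state the quantitative results, we set
\[
 \lambda:=\inf_{\varphi\in\cE^1,\ J(\varphi)>0}\frac{\KNA(\varphi)}{J(\varphi)},
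 \qquad
 \lambda_\beta:=\inf_{\varphi\in\cH,\ J(\varphi)>0}\frac{\K^\beta(\varphi)}{J(\varphi)}.
\]
Let $\alpha>0$ be the $\alpha$-invariant of $(X,B;L)$, and fix $\kappa\geq0$ such that $\kappa L\pm(K_X+B)$ are nef.

\begin{theorem}[See Theorem \ref{thm:thresholds} and Section \ref{sec:examples}]\label{thm:intro-rate}
For every $\beta\geq\alpha$,
\[
 \frac{\alpha^{n+1}}{n\beta^n}\ \leq\ \lambda-\lambda_\beta\ \leq\
 \frac{(\lambda+2n\kappa)^2+\frac18(n+1)^4\kappa^2}{\beta}.
\]
The first inequality is an equality for every principally polarised abelian variety. For $(\PP^n,\mathcal O(1))$, the difference $\lambda-\lambda_\beta$ has exact order $\beta^{-1}$.
\end{theorem}

No semistability is assumed here. In particular, a uniformly $\hK$-stable pair is uniformly $\K^\beta$-stable beyond an explicit value of $\beta$, and $\K^\beta$-semistability gives an explicit positive lower bound for $\lambda$. The same rates hold in the normalisation of \cite{Pap26} (Corollary \ref{cor:pap}).

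The implication (i)$\Rightarrow$(ii) comes from the following existence result.

\begin{theorem}[See Theorem \ref{thm:thresholds}]\label{thm:intro-min}
There exists $\varphi\in\cE^1$ with $J(\varphi)=1$ and $\KNA(\varphi)=\lambda$.
\end{theorem}

Let us describe the proofs. As in \cite{DZ25,Pap26}, we compare $\varphi\in\cH$ with the psh envelope $P_\beta\varphi$ of $\varphi+A/\beta$, where $A$ is the log discrepancy. The $\beta$-entropy of $\varphi$ exceeds the entropy of $P_\beta\varphi$ by $\beta$ times a Dirichlet-type energy of their difference. This term is dropped in \cite{Pap26}. We use it to absorb the square-root error coming from the Hodge index theorem, which gives the rate $\beta^{-1}$. The opposite bound follows from a monotonicity formula for the energy of envelopes (Lemma \ref{lem:monotone}).

Theorem \ref{thm:intro-min} needs a substitute for compactness. Metrics of bounded entropy need not subconverge in $\cE^1$, even up to constants, as one sees by deforming to the normal cones of distinct points. We show that a bound on the $\beta$-entropy places a metric within $O(1/\beta)$ of a fixed algebraic family of test configurations. We then take generic limits in all these families at once. Generic limits go back to de Fernex--Musta\c t\u a and Koll\'ar \cite{dFM09,Kol08}. Blum and Blum--Jonsson \cite{Blu18,BlJ20} combined them with multiplier ideals to construct minimising valuations, and we adapt that strategy to metrics.

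Finally, we treat automorphisms. Given a torus $\TT$ acting on $(X,B;L)$, we restrict to invariant metrics and replace $J$ by its infimum $J_\TT$ over product twists. Following \cite{Pap26}, we replace $\K^\beta$ by its supremum $\K^\beta_\TT$ over product twists.

\begin{theorem}[See Theorems \ref{thm:thresholds} and \ref{thm:main}]\label{thm:intro-torus}
Suppose that the Futaki character vanishes on $\TT$. Then Theorem \ref{thm:intro-main}, the inequalities of Theorem \ref{thm:intro-rate}, and Theorem \ref{thm:intro-min} hold modulo $\TT$.
\end{theorem}

When $\Aut^0(X,L)$ is nontrivial, this settles the question of Boucksom--Jonsson only in a torus-equivariant form; see Remark \ref{rem:csck}.

\subsection*{Structure of the paper}
Section \ref{sec:prelim} fixes conventions and lists the results we quote from pluripotential theory. Section \ref{sec:comparison} contains the two comparisons between $\KNA$ and $\K^\beta$. In Section \ref{sec:generic} we construct generic limits. In Section \ref{sec:consequences} we prove the main theorems and compute the extremal examples.

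\section{Non-Archimedean preliminaries and stability notions}\label{sec:prelim}

We work with a complex projective klt pair $(X,B)$ of dimension $n\geq1$, where $B$ is an effective $\QQ$-divisor, and an ample $\QQ$-line bundle $L$ of volume $V=(L^n)$. We fix $\kappa$ as in the introduction and put
\[
 \alpha:=\inf\{\operatorname{lct}(X,B;D)\mid 0\leq D\sim_\QQ L\}.
\]
This number is positive because the pair is klt \cite[\S9]{BHJ17}. All functionals are non-Archimedean, and we keep the superscript NA only on $\KNA$.

\subsection{Valuations and models}

Let $\Xan$ be the Berkovich analytification for the trivial absolute value. Let $\Xdiv$ be the set of rational divisorial valuations, including the trivial valuation $\vtriv$. We denote by $A:\Xan\to[0,+\infty]$ the greatest lower semicontinuous extension of the log discrepancy of $(X,B)$ \cite[Appendix A]{BJ23}. By maximality, a continuous function satisfying $f\leq A$ on $\Xdiv$ satisfies it on $\Xan$.

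Let $\tau$ be the coordinate on $\mathbb A^1\subset\PP^1$. The Gauss extension of $v$ is given by $\sigma(v)(\sum f_k\tau^k)=\min_k\{v(f_k)+k\}$. A \emph{model} is a normal variety $\cX$ with a projective $\mathbb G_m$-equivariant morphism $\rho:\cX\to X\times\PP^1$ which is an isomorphism away from $\tau=0$. An $\RR$-Cartier divisor $D$ supported on $\cX_0$ is called \emph{vertical}. It defines a continuous \emph{model function} $f_D(v):=\sigma(v)(D)$, and $f_D\geq0$ if and only if $D$ is effective.

We write $\widetilde A$ for the log discrepancy of the pair $(X\times\PP^1,B\times\PP^1+X\times\{0\})$. On $\Xdiv$ we have $\widetilde A\circ\sigma=A$ \cite[\S4.4]{BHJ17}.

\begin{lemma}\label{lem:finite-check}
Let $D$ be a vertical divisor on a model $\cX$, and let $\cY$ be a $\mathbb G_m$-equivariant log resolution of the above pair dominating $\cX$. Then $f_D\leq A$ if and only if $\ord_F(D)\leq\widetilde A(\ord_F)$ for every component $F$ of $\cY_0$.
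\end{lemma}

\begin{proof}
Each $\ord_F$ is a positive multiple of $\sigma(v)$ for some $v\in\Xdiv$, so the condition is necessary. Conversely, let $\Delta$ be the crepant boundary on $\cY$. The condition says that the simple normal crossing divisor $\Delta+D$ has coefficients at most one. Hence $\widetilde A(w)\geq w(D)$ for every divisorial valuation $w$, and we take $w=\sigma(v)$.
\end{proof}

\subsection{Metrics, energy and distance}

The space $\cH$ of ample test-configuration metrics consists of the functions
\begin{equation}\label{eq:FS}
 \varphi=\frac1d\max_i\{\log|s_i|+w_i\}.
\end{equation}
Here the $s_i\in H^0(X,dL)$ are finitely many nonzero sections without common zero, $w_i\in\mathbb Z$, and $\log|s|(v)=-v(s)$. The uniform closure of $\cH$ is the space $\CPSH$ of continuous psh metrics. It is convex, stable under maxima, and contained in the space $\cE^1$ of psh metrics of finite energy. Every psh metric satisfies $\sup\varphi=\varphi(\vtriv)$. Keeping in \eqref{eq:FS} only a term with maximal $w_i$, and passing to uniform limits, we obtain
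\begin{equation}\label{eq:alpha}
 \varphi\geq\sup\varphi-A/\alpha\qquad\text{for }\varphi\in\CPSH.
\end{equation}

Each $\varphi\in\cH$ is the model function of a divisor $D_\varphi$ such that $\cL_\varphi:=L+D_\varphi$ is relatively semiample; pullbacks are omitted from the notation. For $\theta\in N^1(X)_\RR$, put $\tr(\theta):=nV^{-1}(\theta\cdot L^{n-1})$. The energy, the Monge--Amp\`ere measure and the derivative of the energy in the direction $\theta$ are given by
\[
 E(\varphi)=\frac{\cL_\varphi^{n+1}}{(n+1)V},\qquad
 \int f_D\MA(\varphi)=\frac{D\cdot\cL_\varphi^n}{V},\qquad
 \nabla_\theta E(\varphi)=\frac{\theta\cdot\cL_\varphi^n}{V}-\tr(\theta)E(\varphi).
\]
They extend to $\cE^1$. We set $R:=\nabla_{K_X+B}E$ and
\[
 J_\psi(\varphi):=E(\psi)-E(\varphi)+\int(\varphi-\psi)\MA(\psi),\qquad
 I(\varphi,\psi):=J_\psi(\varphi)+J_\varphi(\psi).
\]
Thus $J(\varphi):=J_0(\varphi)=\sup\varphi-E(\varphi)$, which vanishes only on constants. The minimum norm is $\|\varphi\|_m:=J_\varphi(0)=\nabla_LE(\varphi)$.

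The pair $(X,L)$ has the envelope property. This is \cite[Theorem 5.20]{BJ22} when $X$ is smooth, and the main theorem of \cite{FHX26} covers every normal projective variety. We may therefore use the following facts from \cite[\S\S5, 7, 8, 12]{BJ22}, \cite[Theorem B and \S5]{BJ25} and \cite[\S2]{BJ23}.
\begin{enumerate}[label=\textup{(P\arabic*)}]
\item\label{P:env} For continuous $f$, the largest psh metric $P(f)\leq f$ exists and is continuous, and $\MA(P(f))$ is supported on $\{P(f)=f\}$.
\item\label{P:metric} The Darvas metric $d_1$ on $\cE^1$ is complete, and $\cH$ is dense. We have $d_1(\varphi,\psi)=E(\psi)-E(\varphi)$ if $\varphi\leq\psi$, and $d_1(\varphi,\psi)=E(\varphi)+E(\psi)-2E(P(\min\{\varphi,\psi\}))$ on $\CPSH$. Convergence for $d_1$ implies weak convergence of Monge--Amp\`ere measures.
\item\label{P:J} On $\cE^1$ we have $0\leq J_\psi(\varphi)\leq nJ_\varphi(\psi)$.
\item\label{P:cont} The functionals $E$, $\sup$, $\nabla_\theta E$ and $(\varphi,\psi)\mapsto J_\psi(\varphi)$ are uniformly continuous on $d_1$-bounded sets.
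\end{enumerate}
The triangle inequality gives
\begin{equation}\label{eq:max}
 d_1(\varphi,\psi)\leq2E(\max\{\varphi,\psi\})-E(\varphi)-E(\psi).
\end{equation}
The norm $\|\varphi\|_1:=\inf_{c\in\RR}d_1(\varphi,c)$ satisfies $c_JJ\leq\|\cdot\|_1\leq J$ for a dimensional constant $c_J>0$; see \cite[Lemma 5.12]{BJ25} and \cite[Lemma 2.6]{Pap26}.

\subsection{The Mabuchi functionals}

On $\cE^1$ we put
\[
 \Ent(\varphi):=\int A\MA(\varphi),\qquad \KNA:=\Ent+R.
\]
Both are lower semicontinuous. For $\varphi\in\cH$ and real $\beta>0$, let $\cS_\beta(\varphi)$ be the set of $\psi\in\CPSH$ with $\psi\leq\varphi+A/\beta$, and put
\[
 \Ent^\beta(\varphi):=\beta\sup_{\psi\in\cS_\beta(\varphi)}\bigl(E(\psi)-E(\varphi)\bigr)\geq0,
 \qquad \K^\beta:=\Ent^\beta+R.
\]
By uniform approximation from below, the supremum may be taken over $\cS_\beta(\varphi)\cap\cH$. For smooth $X$, $B=0$ and rational $\beta>1$, these are the functionals of \cite[\S\S8--9]{DZ25} and \cite{Pap26}. All our functionals are homogeneous for the scaling $(t\cdot\varphi)(v)=t\varphi(t^{-1}v)$, $t\in\QQ_{>0}$.

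\subsection{Product twists}

Fix a torus $\TT$, possibly trivial, acting faithfully on $(X,B)$, and a linearisation of a multiple of $L$. Let $N_\QQ\subset N_\RR$ be its spaces of rational and real cocharacters. For $\psi\in\cH$, the function $\psi^\TT:=\sup_{g\in\TT}g^*\psi$ lies in $\cH$: it is obtained from \eqref{eq:FS} by replacing each $s_i$ with its nonzero weight components. The space $\cH_\TT$ of invariant elements of $\cH$ therefore consists of the metrics \eqref{eq:FS} in which each $s_i$ is a weight vector, say of weight $a_i$. We let $\cE^1_\TT$ be the closure of $\cH_\TT$ in $\cE^1$.

For $\xi\in N_\QQ$, the \emph{twist} $\xi\star\varphi$ is obtained by replacing $w_i$ with $w_i+\langle a_i,\xi\rangle$. Since $t\cdot(\xi\star\varphi)=(t\xi)\star(t\cdot\varphi)$, we can always reduce to integral $\xi$. Such a $\xi$ defines an automorphism of $(X,B;L)\times\mathbb G_m$. A $\TT$-equivariant model dominating its graph has, over $\mathbb A^1$, two maps $\rho,\rho'$ to $X\times\mathbb A^1$. The line bundle which represents $\varphi$ through $\rho$ represents $\xi\star\varphi$ through $\rho'$. We put $\Fut(\xi):=\KNA(\xi\star0)$ for $\xi\in N_\QQ$.

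\begin{lemma}\label{lem:twist}
Twisting preserves the order, differences of energies, and $d_1$ on $\cH_\TT$, and
\begin{equation}\label{eq:twist}
 \KNA(\xi\star\varphi)=\KNA(\varphi)+\Fut(\xi).
\end{equation}
It extends to a continuous isometric action of $N_\RR$ on $\cE^1_\TT$. The functional
\[
 J_\TT(\varphi):=\inf_{\xi\in N_\QQ}J(\xi\star\varphi)
\]
is continuous on $\cE^1_\TT$. It vanishes exactly on the \emph{products} $\xi\star0+c$, where $\xi\in N_\RR$ and $c\in\RR$.
\end{lemma}

\begin{proof}
Represent $\varphi,\psi\in\cH_\TT$ on a common equivariant model, and put $F:=\cL_\psi-\cL_\varphi$. Then $\varphi\leq\psi$ means that $F\geq0$. By \cite[\S7]{BHJ17},
\[
 \KNA(\varphi)=V^{-1}K^{\log}\cdot\cL_\varphi^n-\tr(K_X+B)E(\varphi),
\]
where $K^{\log}$ is the log canonical class of the model over $\PP^1$, boundary included. So $E(\psi)-E(\varphi)$ and $\KNA(\psi)-\KNA(\varphi)$ are sums of intersection numbers having the vertical divisor $F$ as a factor. These depend only on the family over $\mathbb A^1$, and are the same for $\rho$ and $\rho'$. This proves the claims on order and energy, and \eqref{eq:twist}.

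Next, $d_1(\varphi,\psi)$ is the infimum of $E(\varphi)+E(\psi)-2E(\chi)$ over $\chi\in\cH$ below both metrics. We may replace $\chi$ by $\chi^\TT$, so twisting is isometric. The action extends because $|\xi\star\varphi-\xi'\star\varphi|\leq C|\xi-\xi'|$, with $C$ independent of $\varphi$.

Suppose that $\varphi,\psi$ are close and lie in a given ball, and that $\xi$ almost computes $J_\TT$ for one of them. After a common translation, $\xi\star\varphi$ and $\xi\star\psi$ are close and lie in a fixed ball. Continuity of $J_\TT$ thus follows from \ref{P:cont}. Finally,
\[
 J(\xi\star\varphi)\geq\|\xi\star0\|_1-d_1(\varphi,0).
\]
The function $\xi\mapsto\|\xi\star0\|_1$ is continuous and homogeneous. It is positive for $\xi\neq0$ because the action is faithful. Hence the infimum is attained in $N_\RR$, and the last claim follows.
\end{proof}

By \eqref{eq:twist}, $\Fut$ is linear, and we extend it linearly to $N_\RR$. For $\varphi\in\cH_\TT$, we put
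\[
 \K^\beta_\TT(\varphi):=\sup_{\xi\in N_\QQ}\K^\beta(\xi\star\varphi).
\]

\begin{definition}
We say that, \emph{modulo $\TT$}, the pair $(X,B;L)$ is
\begin{enumerate}[label=\textup{(\alph*)}]
\item \emph{$\hK$-stable} if $\KNA\geq0$ on $\cE^1_\TT$, with equality only on products;
\item \emph{uniformly $\hK$-stable} if $\KNA\geq\gamma J_\TT$ on $\cE^1_\TT$ for some $\gamma>0$;
\item \emph{$\K^\beta$-semistable} if $\Fut=0$ and $\K^\beta_\TT\geq0$ on $\cH_\TT$;
\item \emph{uniformly $\K^\beta$-stable} if $\Fut=0$ and $\K^\beta_\TT\geq\gamma J_\TT$ on $\cH_\TT$ for some $\gamma>0$.
\end{enumerate}
\end{definition}

For trivial $\TT$, these are the conditions of Theorem \ref{thm:intro-main}.

\section{Sharp comparison of the Mabuchi functionals}\label{sec:comparison}

\subsection{The log-discrepancy metric}

Let $\varphi\in\cH$. The set $\cS_\beta(\varphi)$ contains $\varphi$ and is stable under maxima. Its members satisfy $\sup\psi\leq\sup\varphi$, since $A(\vtriv)=0$. By \eqref{eq:max}, every sequence in $\cS_\beta(\varphi)$ maximising $E$ is Cauchy, and all such sequences have the same limit. We call this limit the \emph{log-discrepancy metric} $P_\beta\varphi\in\cE^1$.

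A maximising sequence can be chosen above any given member of $\cS_\beta(\varphi)$. It can also be chosen in $\cH$ and above $\varphi$. Hence $\sup P_\beta\varphi=\sup\varphi$, and
\begin{equation}\label{eq:distance}
 d_1(\varphi,P_\beta\varphi)=E(P_\beta\varphi)-E(\varphi)=J(\varphi)-J(P_\beta\varphi)=\beta^{-1}\Ent^\beta(\varphi).
\end{equation}
If $\varphi\in\cH_\TT$, replacing $\psi$ by $\psi^\TT$ gives such a sequence in $\cH_\TT$, so $P_\beta\varphi\in\cE^1_\TT$.

The equality below expresses the orthogonality property of the envelope; compare \cite[\S1.3]{DZ26} in the smooth case.

\begin{proposition}\label{prop:variational}
For $\varphi\in\cH$ and $\chi\in\cE^1$, we have
\begin{equation}\label{eq:variational}
 \Ent^\beta(\varphi)\leq\Ent(\chi)+\beta J_\chi(\varphi)-\beta J_\chi(P_\beta\varphi).
\end{equation}
Moreover,
\begin{equation}\label{eq:identity}
 \Ent^\beta(\varphi)=\Ent(P_\beta\varphi)+\beta J_{P_\beta\varphi}(\varphi).
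\end{equation}
In particular, $\Ent^\beta(\varphi)=\min_\chi\{\Ent(\chi)+\beta J_\chi(\varphi)\}$ is nondecreasing in $\beta$.
\end{proposition}

\begin{proof}
For every $\psi\in\CPSH$, the definition of $J_\chi$ gives
\begin{equation}\label{eq:cocycle}
 E(\psi)-E(\varphi)=\int(\psi-\varphi)\MA(\chi)+J_\chi(\varphi)-J_\chi(\psi).
\end{equation}
If $\psi\in\cS_\beta(\varphi)$, the integral is at most $\Ent(\chi)/\beta$. Taking a maximising sequence proves \eqref{eq:variational}. The case $\chi=P_\beta\varphi$ is one inequality in \eqref{eq:identity}.

For the other, fix a continuous function $f\leq A$ and a maximising sequence $(\psi_i)$. Then $\psi_i':=P(\max\{\psi_i,\varphi+f/\beta\})$ lies in $\cS_\beta(\varphi)$ and dominates $\psi_i$, so it is also maximising. By \ref{P:env}, we have $\beta(\psi_i'-\varphi)\geq f$ on the support of $\MA(\psi_i')$. Thus \eqref{eq:cocycle}, with $\psi=\chi=\psi_i'$, gives
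\[
 \beta\bigl(E(\psi_i')-E(\varphi)\bigr)\geq\int f\MA(\psi_i')+\beta J_{\psi_i'}(\varphi).
\]
We let $i\to\infty$ and take the supremum over $f$. Since $A$ is lower semicontinuous, this proves \eqref{eq:identity}.
\end{proof}

The next statement is known for manifolds \cite[\S8]{BJ26}. We include a proof covering klt pairs.

\begin{lemma}\label{lem:twist-E1}
Formula \eqref{eq:twist} holds on $\cE^1_\TT$ for all $\xi\in N_\RR$.
\end{lemma}

\begin{proof}
Let $\chi\in\cE^1_\TT$. Let $\mathcal F$ be the set of model functions $f_D\leq A$ defined on $\TT$-equivariant models, and put $e:=\sup_{f\in\mathcal F}\int f\MA(\chi)$. We claim that $\Ent(\chi)=e$. Clearly $\Ent(\chi)\geq e$, so we may assume that $e$ is finite. Choose $\varphi_j\to\chi$ in $\cH_\TT$ with $J_\chi(\varphi_j)\leq j^{-2}$. For $\psi\in\cS_j(\varphi_j)\cap\cH_\TT$ we have $j(\psi-\varphi_j)\in\mathcal F$, so \eqref{eq:cocycle} gives $\Ent^j(\varphi_j)\leq e+1/j$. By \eqref{eq:distance} and \eqref{eq:identity}, the metrics $P_j\varphi_j$ tend to $\chi$ and have entropy at most $e+1/j$. The claim follows by lower semicontinuity.

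Let $\xi$ be integral. The log discrepancies computed through $\rho'$ and through $\rho$ differ by the order along a fixed vertical $\QQ$-Cartier divisor $G$, namely the difference of the two crepant boundaries on the normalised graph. Given $f=f_D$, let $f'$ be the model function of $D+G$ read through $\rho'$. Lemma \ref{lem:finite-check}, on a common $\TT\times\mathbb G_m$-equivariant log resolution, shows that $f\mapsto f'$ is a bijection of $\mathcal F$. Moreover,
\[
 \int f'\MA(\xi\star\chi)=\int(f+f_G)\MA(\chi).
\]
Indeed, for $\chi\in\cH_\TT$ both sides equal $V^{-1}(D+G)\cdot\cL_\chi^n$, and both are continuous in $\chi$. Taking suprema over $\mathcal F$, we find that $\KNA(\xi\star\chi)=\KNA(\chi)+\Phi(\chi)$, where
\[
 \Phi(\chi):=\int f_G\MA(\chi)+R(\xi\star\chi)-R(\chi).
\]
The functional $\Phi$ is continuous and equals $\Fut(\xi)$ on $\cH_\TT$, hence everywhere.

Rational $\xi$ are handled by scaling. For real $\xi$, lower semicontinuity gives $\KNA(\xi\star\chi)\leq\KNA(\chi)+\Fut(\xi)$. Applying this to $-\xi$ and $\xi\star\chi$ gives equality.
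\end{proof}

\subsection{A monotonicity formula and the upper comparison}

\begin{lemma}\label{lem:monotone}
Let $\varphi\in\CPSH$, let $f$ be continuous, and put
\[
 g(t):=E(\varphi)+t\int f\MA(\varphi)-E\bigl(P(\varphi+tf)\bigr).
\]
Then $g(t)/t^{n+1}$ is nonincreasing on $(0,\infty)$.
\end{lemma}

\begin{proof}
Write $\chi_t:=P(\varphi+tf)$. By \ref{P:J} and \ref{P:env}, for all $s,t$,
\[
 E(\chi_s)-E(\chi_t)\leq\int(\chi_s-\chi_t)\MA(\chi_t)\leq(s-t)\int f\MA(\chi_t).
\]
So $g$ is convex, and $p(t):=\int f\,(\MA(\varphi)-\MA(\chi_t))$ is a subgradient at $t$. Put $b:=\int(\varphi+tf-\chi_t)\MA(\varphi)\geq0$. Using \ref{P:env} again, we obtain
\[
 g(t)=b+J_\varphi(\chi_t),\qquad tp(t)=b+I(\varphi,\chi_t).
\]
By \ref{P:J}, $I(\varphi,\chi_t)\leq(n+1)J_\varphi(\chi_t)$. Thus $tg'\leq(n+1)g$ almost everywhere. Since $g$ is locally Lipschitz, the result follows.
\end{proof}

We record two consequences. The first is a valuative Moser--Trudinger inequality; envelopes are used for a related purpose on K\"ahler manifolds in \cite{DGL21}. For the second, we set
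\[
 c_\beta:=\frac\beta n\min\Bigl\{1,\frac\alpha\beta\Bigr\}^{n+1}>0,
\]
so that $c_\beta=\alpha^{n+1}/(n\beta^n)$ when $\beta\geq\alpha$.

\begin{corollary}\label{cor:monotone}
Let $\varphi\in\cH$ satisfy $\sup\varphi=0$. Then:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\varphi+A/\beta\geq-(\beta/\alpha)^nJ(\varphi)$ for every $\beta\geq\alpha$;
\item $\beta J_\varphi(P_\beta\varphi)\geq c_\beta J(\varphi)$ for every $\beta>0$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (i), we apply Lemma \ref{lem:monotone} to the metric $0$ and the function $\varphi$. For $t\geq1$ it gives $\sup P(t\varphi)\geq E(P(t\varphi))\geq-t^{n+1}J(\varphi)$. By \eqref{eq:alpha},
\[
 t\varphi\geq P(t\varphi)\geq-t^{n+1}J(\varphi)-A/\alpha,
\]
and we take $t=\beta/\alpha$.

For (ii), put $u:=\min\{1,\alpha/\beta\}$. By \eqref{eq:alpha}, $(1-u)\varphi\in\cS_\beta(\varphi)$. Let $\psi\in\cS_\beta(\varphi)$ satisfy $\psi\geq(1-u)\varphi$, and apply Lemma \ref{lem:monotone} to $\varphi$ and $f:=\psi-\varphi$. Then $g(1)=J_\varphi(\psi)$. The function $\varphi+f/u$ vanishes at $\vtriv$, so its envelope has nonpositive energy. Since $f/u\geq-\varphi$, it follows that
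\[
 g(1/u)\geq E(\varphi)-\int\varphi\MA(\varphi)=J_\varphi(0)\geq J(\varphi)/n.
\]
Therefore $J_\varphi(\psi)\geq u^{n+1}J(\varphi)/n$, and we let $\psi$ tend to $P_\beta\varphi$.
\end{proof}

\begin{theorem}\label{thm:upper}
For every $\beta>0$ we have $\K^\beta\leq\KNA-c_\beta J$ on $\cH$. More generally, given $\beta,\varepsilon>0$, there is $\delta>0$ such that
\[
 \K^\beta(\varphi)\leq\KNA(\chi)-(c_\beta-\varepsilon)J(\varphi)
\]
whenever $\varphi\in\cH$, $\chi\in\cE^1$ and $d_1(\varphi,\chi)\leq\delta J(\varphi)$.
\end{theorem}

\begin{proof}
The case $J(\varphi)=0$ is trivial. Otherwise $J(\varphi)$ is a positive rational number. After translating and scaling both metrics, we may assume that $\sup\varphi=0$ and $J(\varphi)=1$. By \eqref{eq:variational},
\[
 \K^\beta(\varphi)\leq\KNA(\chi)+\bigl[R(\varphi)-R(\chi)+\beta J_\chi(\varphi)-\beta J_\chi(P_\beta\varphi)\bigr].
\]
For $\chi=\varphi$, the bracket is at most $-c_\beta$ by Corollary \ref{cor:monotone}(ii). For $\delta\leq1$, the three metrics involved lie within distance $2$ of $0$. By \ref{P:cont}, the bracket is at most $-c_\beta+\varepsilon$ once $\delta$ is small, uniformly in $\varphi$.
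\end{proof}

\subsection{Intersection estimates and the lower comparison}

Let $\varphi,\psi$ be relatively nef model metrics, represented on a common model. For $s\in[0,1]$, put
\[
 F:=D_\psi-D_\varphi,\qquad D_s:=D_\varphi+sF,\qquad \cL_s:=L+D_s,\qquad \chi_s:=f_{D_s}.
\]
By the relative Hodge index theorem \cite[Lemma 6.14]{BHJ17}, the intersection form on vertical divisors defined by $n-1$ relatively nef classes is negative semidefinite. Expanding $\cL_s=(1-s)\cL_\varphi+s\cL_\psi$, we obtain
\begin{equation}\label{eq:q}
 q(s):=-\frac{d^2}{ds^2}E(\chi_s)=-\frac nVF^2\cdot\cL_s^{n-1}=\sum_{j=0}^{n-1}b_js^j(1-s)^{n-1-j},\qquad b_j\geq0.
\end{equation}
Taylor's formula gives $J_\psi(\varphi)=\int_0^1sq(s)\,ds$ and $I(\varphi,\psi)=\int_0^1q(s)\,ds$. Since $q(s)\geq s^{n-1}q(1)$, we deduce that
\begin{equation}\label{eq:top}
 -\frac nVF^2\cdot\cL_\psi^{n-1}\leq(n+1)J_\psi(\varphi).
\end{equation}

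The next estimate follows the Hodge index approach of \cite[Theorem 1.2]{Pap26}. The difference is that the square-root term is controlled by $J_\psi(\varphi)$ rather than by $d_1(\varphi,\psi)$.

\begin{lemma}\label{lem:R}
We have $|R|\leq2n\kappa J$ on $\cE^1$. If $\varphi\leq\psi$ lie in $\cH$, and $\beta>0$ satisfies $\beta\geq\frac12(n+1)^2\kappa$, then
\[
 R(\psi)-R(\varphi)\leq2n\kappa\,d_1(\varphi,\psi)+\beta J_\psi(\varphi)+\frac{(n+1)^4\kappa^2}{8\beta}J(\varphi).
\]
\end{lemma}

\begin{proof}
Both classes $\theta=\kappa L\mp(K_X+B)$ are nef and satisfy $\tr(\theta)\leq2n\kappa$. As $F$ is effective, $\theta\cdot(\cL_\psi^n-\cL_\varphi^n)\geq0$. Thus $\nabla_\theta E(\psi)-\nabla_\theta E(\varphi)\geq-2n\kappa\,d_1(\varphi,\psi)$, that is,
\begin{equation}\label{eq:R-norm}
 |R(\psi)-R(\varphi)|\leq\kappa\bigl(\|\psi\|_m-\|\varphi\|_m\bigr)+2n\kappa\,d_1(\varphi,\psi).
\end{equation}
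Taking $\psi$ to be the constant $\sup\varphi$ proves the first claim on $\cH$, hence on $\cE^1$.

Now put $h(s):=\|\chi_s\|_m=E(\chi_s)-V^{-1}D_s\cdot\cL_s^n$. Then $h'(s)=-nV^{-1}D_s\cdot F\cdot\cL_s^{n-1}$. The Cauchy--Schwarz inequality and \eqref{eq:top}, applied to the pair $(0,\chi_s)$, give $(h')^2\leq(n+1)hq$. Writing $Q:=J_\psi(\varphi)$ and integrating, we obtain
\[
 \sqrt{h(1)}-\sqrt{h(0)}\leq\tfrac12\sqrt{(n+1)I(\varphi,\psi)}\leq\tfrac12(n+1)\sqrt Q.
\]
Consequently,
\[
 \kappa\bigl(h(1)-h(0)\bigr)\leq(n+1)\kappa\sqrt{Qh(0)}+\frac{(n+1)^2\kappa}{4}Q
 \leq\beta Q+\frac{(n+1)^2\kappa^2}{2\beta}h(0).
\]
Since $h(0)\leq nJ(\varphi)\leq\frac14(n+1)^2J(\varphi)$, the result follows from \eqref{eq:R-norm}.
\end{proof}

For $\Lambda\geq-2n\kappa$, we set $C_\Lambda:=(\Lambda+2n\kappa)^2+\frac18(n+1)^4\kappa^2$.

\begin{theorem}\label{thm:lower}
Let $\varphi\in\cH$ and $\beta>0$. If $\beta\geq\frac12(n+1)^2\kappa$, then
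\begin{equation}\label{eq:lower}
 \K^\beta(\varphi)\geq\KNA(P_\beta\varphi)-\frac{2n\kappa}\beta\Ent^\beta(\varphi)-\frac{(n+1)^4\kappa^2}{8\beta}J(\varphi).
\end{equation}
For any $\beta>0$, if $\KNA(P_\beta\varphi)\geq\Lambda J(P_\beta\varphi)-\varepsilon$ with $\Lambda\geq-2n\kappa$ and $\varepsilon\geq0$, then
\[
 \K^\beta(\varphi)\geq(\Lambda-C_\Lambda/\beta)J(\varphi)-\varepsilon.
\]
\end{theorem}

\begin{proof}
Passing to the limit along a maximising sequence, we see that Lemma \ref{lem:R} holds for $\psi=P_\beta\varphi$. The term $\beta J_\psi(\varphi)$ then cancels with the one in \eqref{eq:identity}, and we obtain \eqref{eq:lower}.

Put $x:=\Lambda+2n\kappa\geq0$. If $\beta<\frac12(n+1)^2\kappa$, then $\beta x\leq x^2+\beta^2/4\leq C_\Lambda$. In this case the second claim follows from $\K^\beta\geq R\geq(\Lambda-x)J$. Otherwise, we may assume that $\K^\beta(\varphi)<\Lambda J(\varphi)$, so that $\Ent^\beta(\varphi)\leq xJ(\varphi)$. By \eqref{eq:lower} and \eqref{eq:distance},
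\[
 \K^\beta(\varphi)\geq\Lambda J(\varphi)-\varepsilon-\frac x\beta\Ent^\beta(\varphi)-\frac{(n+1)^4\kappa^2}{8\beta}J(\varphi)
 \geq\Bigl(\Lambda-\frac{C_\Lambda}\beta\Bigr)J(\varphi)-\varepsilon.\qedhere
\]
\end{proof}

\section{Generic limits of test configurations}\label{sec:generic}

The \emph{type} of a presentation \eqref{eq:FS} consists of $d$ and the list $(w_i)$. For a presentation by weight vectors, it also includes the list $(a_i)$. We call a family of metrics \emph{limited} if its members come with presentations of finitely many types. For limited families in $\cH_\TT$, we use presentations by weight vectors.

\subsection{Approximation by a limited family}

We use Demailly's multiplier ideal approximation, in the form of \cite[\S5]{BBJ21}, on a resolution of $X$. Corollary \ref{cor:monotone}(i) allows us to bound the weights $w_i$ as well as the degree.

\begin{proposition}\label{prop:limited}
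For every integer $\ell\geq\alpha$ there is a limited family in $\cH_\TT$ with the following property. For each $\varphi\in\cH_\TT$ with $\sup\varphi=0$ and $J(\varphi)\leq1$, the family contains a metric $\chi$ such that
\[
 \chi\leq\varphi+A/\ell,\qquad E(\chi)\geq E(\varphi)-1/\ell,\qquad \sup\chi\geq-1/\ell.
\]
\end{proposition}

\begin{proof}
We first make choices that are independent of $\varphi$. Let $\pi:Y\to X$ be a log resolution of $(X,B)$. The crepant boundary has simple normal crossings and coefficients less than one, so $A_Y\leq cA$ on $\Xdiv$ for some $c>0$. Choose a very ample $H$ on $Y$ such that $G:=K_Y+(n+2)H$ has a nonzero section. Since $\pi^*L$ is big, there are $m_0>0$, with $m_0L$ a line bundle, and a nonzero section $s'$ of $m_0\pi^*L-G$. Multiplying $s'$ by a nonzero section of $G$ gives a nonzero $s''\in H^0(X,m_0L)$ with $v(s')\leq v(s'')$ for all $v\in\Xdiv$.

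Fix an integer $M\geq(\ell/\alpha)^n$. Then fix $d>m_0$ such that $dL$ is a globally generated line bundle and
\[
 \frac{m_0/\alpha+c}{d}\leq\frac1\ell,\qquad \frac{(n+1)m_0M+1}{d}\leq\frac1\ell.
\]
We put $m:=d-m_0$ and $\eta:=m_0/d$.

Write $\varphi=r^{-1}\max_i\{\log|s_i|+w_i\}$, where $w_i\leq0$. The sections $\tau^{-w_i}\pi^*s_i$ generate $r\pi^*L\otimes\mathfrak a$ for a $\mathbb G_m$-invariant ideal $\mathfrak a$ on $Y\times\mathbb A^1$, and $\varphi(v)=-\sigma(v)(\mathfrak a)/r$. Let $\mathfrak b:=\mathcal J(\mathfrak a^{m/r})$. It is invariant, so $\mathfrak b=\sum_{k\geq0}\mathfrak b_k\tau^k$. On $\Xdiv$ we have
\begin{equation}\label{eq:demailly}
 m\varphi(v)\leq-\sigma(v)(\mathfrak b)\leq m\varphi(v)+A_Y(v)+1.
\end{equation}
The first inequality holds because $\mathfrak a^m\subset\mathcal J(\mathfrak a^m)\subset\mathfrak b^r$ by subadditivity \cite[\S9.5]{Laz04}. The second follows from the definition of the multiplier ideal, since $\sigma(v)$ has log discrepancy $A_Y(v)+1$ on $Y\times\mathbb A^1$.

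By Nadel vanishing and Castelnuovo--Mumford regularity over $\mathbb A^1$, the sheaf $(G+m\pi^*L)\otimes\mathfrak b$ is globally generated \cite[\S9.4]{Laz04}. We define subspaces of $H^0(Y,d\pi^*L)=H^0(X,dL)$ by
\[
 W_k:=s'\cdot H^0\bigl(Y,(G+m\pi^*L)\otimes\mathfrak b_k\bigr)\quad(0\leq k<dM),\qquad W_{dM}:=H^0(X,dL).
\]
Let $\chi_0:=d^{-1}\max_k\max_{s\in W_k}\{\log|s|-k\}\in\cH$. By global generation, on $\Xdiv$ we have
\[
 \chi_0(v)=\max\Bigl\{-\frac{\sigma(v)(\mathfrak b)+v(s')}{d},\,-M\Bigr\}.
\]
By \eqref{eq:demailly} and \eqref{eq:alpha}, the first term is at most
\[
 \varphi+\frac{-m_0\varphi+A_Y+1}{d}\leq\varphi+\frac A\ell+\frac1d.
\]
By Corollary \ref{cor:monotone}(i), the second is at most $\varphi+A/\ell$. Thus $\chi_0-1/d\leq\varphi+A/\ell$.

In the other direction, \eqref{eq:demailly} gives $\chi_0(v)\geq(1-\eta)\varphi(v)-v(s'')/d$. In particular $\sup\chi_0\geq0$. Put $\varphi':=\max\{\varphi,-M\}$. Distinguishing whether $\varphi(v)\geq-M$, we obtain
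\begin{equation}\label{eq:effective}
 \chi_0(v)+M-(1-\eta)\bigl(\varphi'(v)+M\bigr)+v(s'')/d\geq0.
\end{equation}
Let $L+D_1$ and $L+D_2$ represent $\chi_0+M$ and $\varphi'+M$ on a common model. These classes are relatively nef and the $D_i$ are effective, so they are nef. Furthermore,
\[
 (L+D_1)-(1-\eta)(L+D_2)\sim_\QQ d^{-1}\rho^*\bigl(\operatorname{div}(s'')\times\PP^1\bigr)+D_1-(1-\eta)D_2,
\]
and the right-hand side is effective by \eqref{eq:effective}. Comparing volumes gives
\[
 E(\chi_0)+M\geq(1-\eta)^{n+1}\bigl(E(\varphi')+M\bigr).
\]
As $0\leq E(\varphi')+M\leq M$ and $\varphi'\geq\varphi$, it follows that $E(\chi_0)\geq E(\varphi)-(n+1)\eta M$.

We now set $\chi:=(\chi_0-1/d)^\TT$. Since $\varphi+A/\ell$ is $\TT$-invariant, $\chi$ satisfies the three inequalities. It is presented in degree $d$ by weight bases of the $\TT$-spans of $W_0,\dots,W_{dM}$, so only finitely many types occur.
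\end{proof}

\subsection{Construction of the limit}

Choose a countable algebraically closed field $k_0\subset\CC$ over which $X$, $L$, the components of $B$ and the linearised action of $\TT$ are defined. Fix a nonprincipal ultrafilter $\cU$ on the positive integers. The phrase \emph{almost all $j$} and the symbol $\lim_\cU$ refer to it. The ultrapower $\CC^{\mathbb N}/\cU$ is algebraically closed and has the cardinality of the continuum. We may therefore fix a $k_0$-isomorphism between this field and $\CC$.

For a finite-dimensional $k_0$-vector space $W$, each sequence $z_j\in W_\CC$ then defines, coordinate by coordinate, a point $z_\infty\in W_\CC$. Every point arises in this way. A polynomial over $k_0$ vanishes at $z_\infty$ if and only if it vanishes at $z_j$ for almost all $j$. Hence the same equivalence holds for membership in any locally closed subset defined over $k_0$.

Let $(\chi_j)$ be a limited sequence in $\cH$. Almost all its presentations have the same type. Applying the above construction to their sections gives a presentation of that type, since being nonzero and having no common zero are open conditions defined over $k_0$. We call the resulting metric $\chi_\infty\in\cH$ the \emph{generic limit}. Every element of $\cH$ is a generic limit. The construction preserves $\cH_\TT$. It commutes with maxima and rational twists, which amount to taking powers of sections, concatenating lists and changing the $w_i$.

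\begin{lemma}\label{lem:generic}
Let $(\chi_j)$ and $(\psi_j)$ be limited sequences, and let $t>0$. For almost all $j$, each of $E$, $\sup$ and $R$ takes the same value at $\chi_j$ as at $\chi_\infty$. If $\psi_\infty\leq\chi_\infty+tA$, then $\psi_j\leq\chi_j+tA$ for almost all $j$.
\end{lemma}

\begin{proof}
After a common translation, all the $w_i$ are nonpositive. Let $z_j$ be the list of sections presenting $\chi_j$ and $\psi_j$, and let $Z$ be the smallest $k_0$-variety containing $z_\infty$. Every nonempty $k_0$-open subset of $Z$ contains $z_\infty$ and almost all $z_j$, so we may shrink $Z$ freely. We thus assume that $Z$ is smooth and that all its points define presentations. The supremum $\max_iw_i/d$ is then constant on $Z$.

The universal sections $\tau^{-w_i}s_i$ define two ideals on $X\times\PP^1\times Z$, cosupported over $\tau=0$. Take a $\mathbb G_m$-equivariant log resolution $\cY$, over $k_0$, of these ideals and of the boundary $(B\times\PP^1+X\times\{0\})\times Z$. By generic smoothness, we may shrink $Z$ so that $\cY$ and all strata of the resulting simple normal crossing divisor are smooth over $Z$, and each fibre $\cY_z$ is a log resolution of the corresponding data.

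The functionals $E$ and $R$ are now intersection numbers of fixed $\QQ$-line bundles on the fibres of $\cY\to Z$, so they are constant. Let $F$ be a component of $\{\tau=0\}$ in $\cY$. Along each component of $F_z$, the orders of the two ideals and the log discrepancy are those of $F$. By Lemma \ref{lem:finite-check}, the validity of $\psi_z\leq\chi_z+tA$ is therefore independent of $z\in Z(\CC)$.
\end{proof}

\begin{theorem}\label{thm:limit}
Let $\varphi_j\in\cH_\TT$ satisfy $\sup\varphi_j=0$ and $J(\varphi_j)\leq1$, and suppose that $\K^j(\varphi_j)$ is bounded above. Then there exists $\varphi\in\cE^1_\TT$ such that
\[
 \KNA(\varphi)\leq\lim_\cU\K^j(\varphi_j),\qquad
 J(\xi\star\varphi)=\lim_\cU J(\xi\star\varphi_j)\quad\text{for all }\xi\in N_\QQ.
\]
\end{theorem}

\begin{proof}
By Lemma \ref{lem:R}, the numbers $e_j:=\Ent^j(\varphi_j)$ lie in an interval $[0,C]$. Put $e:=\lim_\cU e_j$. Since $\Ent^\beta$ is nondecreasing in $\beta$, for $t\geq1/j$ and $\psi\in\cH$ we have
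\begin{equation}\label{eq:control}
 \psi\leq\varphi_j+tA\quad\Longrightarrow\quad E(\psi)\leq E(\varphi_j)+te_j.
\end{equation}
For each integer $\ell\geq\alpha$, let $\chi_{j,\ell}$ be the metric attached to $\varphi_j$ by Proposition \ref{prop:limited}. Let $\chi_{\infty,\ell}\in\cH_\TT$ be its generic limit in $j$.

Let $j\geq\ell$ and $\ell'\geq\ell$. The metrics $\varphi_j$, $\chi_{j,\ell}$ and $\chi_{j,\ell'}$ all lie below $\varphi_j+A/\ell$. Hence \eqref{eq:max} and \eqref{eq:control} give
\begin{equation}\label{eq:close}
 d_1(\varphi_j,\chi_{j,\ell})\leq(2C+1)/\ell,
\end{equation}
and \eqref{eq:control} also gives
\[
 2E(\max\{\chi_{j,\ell},\chi_{j,\ell'}\})-E(\chi_{j,\ell})-E(\chi_{j,\ell'})\leq(2C+2)/\ell.
\]
By Lemma \ref{lem:generic}, the last inequality also holds for $j=\infty$. Thus $(\chi_{\infty,\ell})_\ell$ is Cauchy, and we let $\varphi\in\cE^1_\TT$ be its limit.

Let $\Phi$ be one of the functionals $E$, $R$ or $J(\xi\star\cdot)$. It is uniformly continuous on bounded sets, and $\Phi(\chi_{\infty,\ell})=\lim_\cU\Phi(\chi_{j,\ell})$ by Lemma \ref{lem:generic}. Letting $\ell\to\infty$ and using \eqref{eq:close}, we obtain $\Phi(\varphi)=\lim_\cU\Phi(\varphi_j)$.

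It remains to show that $\Ent(\varphi)\leq e$. Put $\beta:=\sqrt\ell$, and take any $\psi_\infty\in\cS_\beta(\chi_{\infty,\ell})\cap\cH$. Write it as the generic limit of a limited sequence $(\psi_j)$. By Lemma \ref{lem:generic}, for almost all $j$,
\[
 \psi_j\leq\chi_{j,\ell}+A/\beta\leq\varphi_j+(1/\beta+1/\ell)A.
\]
So \eqref{eq:control} gives $E(\psi_\infty)\leq E(\varphi)+(1/\beta+1/\ell)e$. We also have $E(\chi_{\infty,\ell})\geq E(\varphi)-1/\ell$. Taking the supremum over $\psi_\infty$, we conclude that
\[
 \Ent^{\sqrt\ell}(\chi_{\infty,\ell})\leq e+(e+1)/\sqrt\ell.
\]
By \eqref{eq:distance}, the metrics $P_{\sqrt\ell}\,\chi_{\infty,\ell}$ tend to $\varphi$. By \eqref{eq:identity}, their entropies are at most $e+(e+1)/\sqrt\ell$. Lower semicontinuity gives $\Ent(\varphi)\leq e$.
\end{proof}

\section{Consequences for stability and thresholds}\label{sec:consequences}

\subsection{Stability thresholds}

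Suppose in this subsection that $\Fut=0$. We define
\[
 \lambda:=\inf_{\varphi\in\cE^1_\TT,\ J_\TT(\varphi)>0}\frac{\KNA(\varphi)}{J_\TT(\varphi)},\qquad
 \lambda_\beta:=\inf_{\varphi\in\cH_\TT,\ J_\TT(\varphi)>0}\frac{\K^\beta_\TT(\varphi)}{J_\TT(\varphi)}.
\]
For trivial $\TT$, these are the thresholds of the introduction. By Lemma \ref{lem:twist-E1}, $\KNA$ is invariant under twists and vanishes on products. Lemma \ref{lem:R}, applied to all twists, gives
\begin{equation}\label{eq:trivial}
 \KNA\geq-2n\kappa J_\TT,\qquad \K^\beta_\TT\geq-2n\kappa J_\TT.
\end{equation}
The Monge--Amp\`ere measure of a product is a Dirac mass, so the deformation to the normal cone of a $\TT$-fixed point, with small parameter, is not a product. Hence $-2n\kappa\leq\lambda<\infty$, and $\KNA\geq\lambda J_\TT$ on all of $\cE^1_\TT$.

\begin{theorem}\label{thm:thresholds}
Suppose that $\Fut=0$. Then:
\begin{enumerate}[label=\textup{(\roman*)}]
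\item $c_\beta\leq\lambda-\lambda_\beta\leq C_\lambda/\beta$ for every $\beta>0$;
\item there exists $\varphi\in\cE^1_\TT$ with $J_\TT(\varphi)=1$ and $\KNA(\varphi)=\lambda$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\chi\in\cE^1_\TT$ satisfy $J_\TT(\chi)>0$, and choose $\varphi_i\in\cH_\TT$ tending to $\chi$. Fix $\varepsilon\in(0,c_\beta)$, and let $\delta$ be as in Theorem \ref{thm:upper}. For large $i$ and every $\xi\in N_\QQ$,
\[
 d_1(\xi\star\varphi_i,\xi\star\chi)=d_1(\varphi_i,\chi)\leq\delta J_\TT(\varphi_i)\leq\delta J(\xi\star\varphi_i).
\]
That theorem therefore gives $\K^\beta_\TT(\varphi_i)\leq\KNA(\chi)-(c_\beta-\varepsilon)J_\TT(\varphi_i)$. Dividing by $J_\TT(\varphi_i)$, and letting $i\to\infty$ and $\varepsilon\to0$, we obtain $\lambda_\beta\leq\KNA(\chi)/J_\TT(\chi)-c_\beta$. This proves the first inequality in (i).

For the second, let $\varphi\in\cH_\TT$ and $\varepsilon>0$. After a rational twist, which changes neither $J_\TT$ nor $\K^\beta_\TT$, we have $J(\varphi)\leq J_\TT(\varphi)+\varepsilon$. The metric $\psi:=P_\beta\varphi$ is a limit of elements of $\cH_\TT$ lying above $\varphi$. Since twisting preserves the order and differences of energies, for every $\xi\in N_\QQ$ we have
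\[
 J(\xi\star\psi)\geq J(\xi\star\varphi)-d_1(\varphi,\psi)\geq J(\varphi)-\varepsilon-d_1(\varphi,\psi)=J(\psi)-\varepsilon.
\]
Thus $J(\psi)-\varepsilon\leq J_\TT(\psi)\leq J(\psi)$, and so $\KNA(\psi)\geq\lambda J(\psi)-|\lambda|\varepsilon$. Theorem \ref{thm:lower} gives
\[
 \K^\beta_\TT(\varphi)\geq\K^\beta(\varphi)\geq(\lambda-C_\lambda/\beta)J(\varphi)-|\lambda|\varepsilon.
\]
Letting $\varepsilon\to0$, we obtain $\K^\beta_\TT\geq(\lambda-C_\lambda/\beta)J_\TT$, as required.

By (i), $\lambda_j<\lambda$ for every integer $j\geq1$. So there are $\varphi_j\in\cH_\TT$ with $J_\TT(\varphi_j)>0$ and $\K^j_\TT(\varphi_j)\leq\lambda J_\TT(\varphi_j)$. After twisting, scaling and translating, we may assume that
\[
 \sup\varphi_j=0,\qquad 1-1/j\leq J_\TT(\varphi_j)\leq J(\varphi_j)=1.
\]
The metric $\varphi$ given by Theorem \ref{thm:limit} then satisfies $J_\TT(\varphi)=J(\varphi)=1$ and $\KNA(\varphi)\leq\lambda$. This proves (ii).
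\end{proof}

We also state the result in the normalisation of \cite[Theorem 1.4]{Pap26}.

\begin{corollary}\label{cor:pap}
Let $X$ be smooth and $B=0$. Let $\lambda'_\infty$ and $\lambda'_\beta$ be the infima of $\KNA/\|\cdot\|_1$ and $\K^\beta/\|\cdot\|_1$ over the nonconstant elements of $\cH$. Then $c_\beta\leq\lambda'_\infty-\lambda'_\beta=O(\beta^{-1})$ as $\beta\to\infty$ in $\QQ$.
\end{corollary}

\begin{proof}
The lower bound follows from Theorem \ref{thm:upper}, since $J\geq\|\cdot\|_1$. For the upper bound we use \cite[Proposition 3.9]{Pap26}, which rests on \cite{Tru26} and gives $\KNA(P_\beta\varphi)\geq\lambda'_\infty\|P_\beta\varphi\|_1$. As $\|\cdot\|_1$ is $1$-Lipschitz, \eqref{eq:distance} yields
\[
 \KNA(P_\beta\varphi)\geq\lambda'_\infty\|\varphi\|_1-|\lambda'_\infty|\Ent^\beta(\varphi)/\beta.
\]
If $\K^\beta(\varphi)<\lambda'_\infty\|\varphi\|_1$, then $\Ent^\beta(\varphi)\leq(|\lambda'_\infty|+2n\kappa/c_J)\|\varphi\|_1$, and we conclude by \eqref{eq:lower}.
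\end{proof}

\subsection{Equivalence of the stability conditions}

\begin{theorem}\label{thm:main}
Let $(X,B;L)$ be a polarised klt pair with a faithful action of a torus $\TT$. The following conditions, all taken modulo $\TT$, are equivalent:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $(X,B;L)$ is $\hK$-stable;
\item it is uniformly $\hK$-stable;
\item it is uniformly $\K^\beta$-stable for every sufficiently large $\beta$;
\item it is $\K^\beta$-semistable for some $\beta>0$.
\end{enumerate}
In \textup{(iii)}, one may take any $\beta>C_\lambda/\lambda$.
\end{theorem}

\begin{proof}
Each condition implies that $\Fut=0$. For (i) and (ii), this is because the linear form $\Fut$ is nonnegative. Theorem \ref{thm:thresholds} therefore applies, and (ii) is equivalent to $\lambda>0$.

Assume (i). The metric given by Theorem \ref{thm:thresholds}(ii) is not a product, so $\lambda>0$. Conversely, (ii) implies (i) by Lemma \ref{lem:twist}.

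Assume (ii), and let $\beta>C_\lambda/\lambda$. Then $\lambda_\beta>0$. The inequality $\K^\beta_\TT\geq\lambda_\beta J_\TT$ also holds where $J_\TT=0$, by \eqref{eq:trivial}. This proves (iii), which implies (iv). Finally, (iv) gives $\lambda\geq\lambda_\beta+c_\beta\geq c_\beta>0$.
\end{proof}

\begin{remark}\label{rem:csck}
Let $X$ be smooth, $B=0$, and $\TT\subset\Aut^0(X,L)$ a maximal torus. Condition (ii) implies that a cscK metric exists \cite{Li22}, and the converse holds by \cite[Theorem B and \S8]{BJ26}. By \cite[Theorem A]{BJ26}, the four conditions are then equivalent to uniform $\hK$-polystability. This last identification is analytic when $\Aut^0(X,L)$ is nontrivial. We do not give an algebraic proof of the passage from invariant metrics to all metrics, nor of the reductivity of $\Aut^0(X,L)$.
\end{remark}

\begin{remark}\label{rem:lc}
The klt assumption cannot be weakened to log canonical. Take $(X,B)=(\PP^1,\{0\}+\{\infty\})$ and $\TT$ trivial, and read the inequality defining $\cS_\beta(\varphi)$ on $\Xdiv$. Then $R=0$, so $\K^\beta\geq0$ for all $\beta$. However, the nonconstant metric in $\cH$ with Monge--Amp\`ere measure $\delta_{\ord_0}$ has $\KNA=0$.
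\end{remark}

\subsection{Optimality of the rates}\label{sec:examples}

In this subsection $B=0$ and $\TT$ is trivial. The two propositions below complete the proof of Theorem \ref{thm:intro-rate}.

\begin{proposition}
Let $(X,\Theta)$ be a principally polarised abelian variety, and let $L=\mathcal O(\Theta)$. Then $\alpha=1$ and, for every $\beta\geq1$,
\[
 \lambda=\frac{n+1}n,\qquad \lambda_\beta=\frac{n+1}n-\frac1{n\beta^n}.
\]
\end{proposition}

\begin{proof}
The pair $(X,\frac1mD)$ is log canonical for every $D\in|m\Theta|$ \cite[Proposition 3.5]{EL97}. Hence $\alpha=1$ and $\Theta$ is reduced. Also $R=0$, since $K_X$ is trivial.

Let $\psi(v):=\max\{-v(\Theta),-1\}$, the metric of the deformation to the normal cone of $\Theta$. For $s\in[0,1]$, the measure $\MA(s\psi)$ has mass $(1-s)^n$ at $\vtriv$. The remaining mass lies on the valuations given by the components of $\Theta$, where $\psi=-1$ and $A=1$. Therefore
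\[
 h_0(s):=-E(s\psi)=\int_0^s\bigl(1-(1-x)^n\bigr)\,dx.
\]
In particular $J(\psi)=n/(n+1)$ and $\Ent(\psi)=1$, so $\lambda\leq(n+1)/n$.

Now let $\varphi\in\cH$ satisfy $\sup\varphi=0$, and put $h(s):=-E(s\varphi)$. Both $h$ and $h_0$ vanish at $0$ together with their first derivatives. By \eqref{eq:q}, the ratio $h''/h_0''$ is nondecreasing on $(0,1)$. Applying the monotone form of l'H\^opital's rule twice, we see that $h/h_0$ is nondecreasing. By \eqref{eq:alpha}, $(1-1/\beta)\varphi\in\cS_\beta(\varphi)$, so
\[
 \K^\beta(\varphi)\geq\beta\bigl(h(1)-h(1-1/\beta)\bigr)
 \geq\beta\Bigl(1-\frac{h_0(1-1/\beta)}{h_0(1)}\Bigr)h(1)
 =\Bigl(\frac{n+1}n-\frac1{n\beta^n}\Bigr)J(\varphi).
\]
Together with Theorem \ref{thm:thresholds}(i), this gives
\[
 \frac{n+1}n-\frac1{n\beta^n}\leq\lambda_\beta\leq\lambda-\frac1{n\beta^n}\leq\frac{n+1}n-\frac1{n\beta^n}.\qedhere
\]
\end{proof}

\begin{proposition}
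For $(\PP^n,\mathcal O(1))$ we have $\lambda=0$ and, for $\beta\geq n$,
\[
 \lambda_\beta\leq\beta\bigl(1-(1-n/\beta)^{n+1}\bigr)-n(n+1)=-\frac{n^3(n+1)}{2\beta}+O(\beta^{-2}).
\]
\end{proposition}

\begin{proof}
Projective space is a K-semistable Fano manifold, so $\KNA\geq0$ on $\cE^1$ by \cite[\S4]{BJ23}. Fix a point $p$, and let $\varphi(v):=\max\{-v(\mathfrak m_p),-1\}\in\cH$. For $s\in[0,1]$, computing on the blow-up of $(p,0)\in\PP^n\times\PP^1$ gives
\[
 E(s\varphi)=-\frac{s^{n+1}}{n+1},\qquad \MA(s\varphi)=s^n\delta_{\ord_p}+(1-s^n)\delta_{\vtriv}.
\]
Thus $J(\varphi)=1/(n+1)$, $\Ent(\varphi)=n$ and $R(\varphi)=-(n+1)\|\varphi\|_m=-n$. In particular $\lambda=0$.

Take $s=1-n/\beta$. Since $A(v)\geq nv(\mathfrak m_p)$, we have $s\varphi\leq\varphi+A/\beta$, with equality on the support of $\MA(s\varphi)$. By \ref{P:J}, every $\psi\in\cS_\beta(\varphi)$ therefore satisfies
\[
 E(\psi)\leq E(s\varphi)+\int(\psi-s\varphi)\MA(s\varphi)\leq E(s\varphi).
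\]
Hence $\K^\beta(\varphi)=\beta(1-s^{n+1})/(n+1)-n$, and we divide by $J(\varphi)$.
\end{proof}

\end{document}
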